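# The quasi-isometric classification of lamplighters over finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-trivial finite group and $H$ a finitely presented group with infinitely many ends. We prove that the quasi-isometry class of $F\wr H$ determines the prime divisors of $|F|$. In particular, $\mathbb Z_2\wr\mathbb F_2$ and $\mathbb Z_3\wr\mathbb F_2$ are not quasi-isometric. Together with theorems of Eskin–Fisher–Whyte and Genevois–Tessera, this completes the quasi-isometric classification of wreath products with finite lamp group and finitely presented base.

## 1. Introduction

Let $F_1,F_2$ be non-trivial finite groups and $H_1,H_2$ infinite finitely presented groups. When are $F_1\wr H_1$ and $F_2\wr H_2$ quasi-isometric? This is the finitely presented case of the opening question of [GT].

**Previous results.** Eskin, Fisher and Whyte [EFW] answered the question when $H_1$ has two ends. Genevois and Tessera [GT] answered it when $H_1$ has one end. They also proved two statements that apply to groups with infinitely many ends.

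- **(K1)** If $F_1\wr H_1$ and $F_2\wr H_2$ are quasi-isometric, then so are $H_1$ and $H_2$.
- **(K2)** If $H_1,H_2$ are non-amenable and quasi-isometric, and $|F_1|,|F_2|$ have the same prime divisors, then $F_1\wr H_1$ and $F_2\wr H_2$ are quasi-isometric.

See [G, Dum] for recent accounts. To my knowledge, no restriction on the lamp groups was known for bases with infinitely many ends, even free groups.

**Theorem A.** *Suppose $H_1$ has infinitely many ends. Then $F_1\wr H_1$ and $F_2\wr H_2$ are quasi-isometric if and only if $H_1,H_2$ are quasi-isometric and $|F_1|,|F_2|$ have the same prime divisors.*

What is new is the necessity of the condition on primes. It supplies the last case of the following classification.

**Corollary B.** *The groups $F_1\wr H_1$ and $F_2\wr H_2$ are quasi-isometric if and only if one of the following holds.*

1. *$H_1,H_2$ are non-amenable and quasi-isometric, and $|F_1|,|F_2|$ have the same prime divisors.*
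2. *$H_1,H_2$ are two-ended, and $|F_1|,|F_2|$ are powers of a common integer.*
3. *$H_1,H_2$ are amenable and one-ended, $|F_1|=q^a$ and $|F_2|=q^b$ for some integers $q,a,b$, and there is a quasi-$(b/a)$-to-one quasi-isometry $H_1\to H_2$ in the sense of [GT].*

**Reduction.** The group $F\wr H$ has a Cayley graph that depends on $F$ only through $|F|$. A quasi-isometry between non-amenable groups is at bounded distance from a bilipschitz bijection [W]. By (K1), (K2) and symmetry, it therefore suffices to prove the following.

**Theorem 1.** *Let $H,H'$ be quasi-isometric finitely presented groups with infinitely many ends, and let $n,m\ge2$. If there is a bilipschitz bijection $\mathbb Z_n\wr H\to\mathbb Z_m\wr H'$, then $m$ divides a power of $n$.*

**Method.** The main case is that of a tree. Over each line of the tree, the lamplighter graph contains horospherical products of two trees. We use the idea behind Ferragut's rigidity theorem for horospherical products [F], which builds on [EFW]: weight the levels of a box equally, test the map on quadrilaterals of vertical paths, and show that a separating level is too small to meet most of these paths.

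Here there is no height function and the groups are non-amenable, so the implementation differs. Section 3 uses quadrilaterals built from random walks. Section 4 replaces coarse differentiation by a counting argument that prevents boxes from folding. Section 5 turns these approximate statements into exact ones, to which we apply a divisibility argument in the spirit of Cooper [C]. Section 6 treats bases that are not virtually free. The use of invariant measures on Gromov's space of quasi-isometries follows Shalom [S].

## 2. The coupling space and a divisibility criterion

Write $G=\mathbb Z_n\wr H=\Lambda\rtimes H$ and $G'=\mathbb Z_m\wr H'=\Lambda'\rtimes H'$. We call $G$ the *source* and $G'$ the *target*. An element consists of a lamp configuration and a *cursor* in the base. A generator either moves the cursor to a neighbour or changes the lamp at the cursor arbitrarily.

For $A\subset H$, let $\Lambda_A$ be the group of finitely supported configurations supported in $A$. Let $\delta_v$ be the configuration equal to $1$ at $v$ and $0$ elsewhere. We write $N_r$ for closed neighbourhoods and $\partial A$ for the edge boundary.

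Fix an integer $K$ for which the set $\Omega$ of $K$-bilipschitz bijections $\omega:G\to G'$ with $\omega(1)=1$ is non-empty. This set is compact, and $G$ acts on it by $(\omega\cdot g)(h)=\omega(g)^{-1}\omega(gh)$. Let $\hat G=\mathbb Z_n^H\rtimes H$ and $\hat G'=\mathbb Z_m^{H'}\rtimes H'$ be the unrestricted wreath products, and put
$$\Sigma=\Omega\times\hat G\times\hat G'.$$
For $\sigma=(\omega,z,z')$, $g\in G$ and $g'\in G'$, define
$$\sigma g=(\omega\cdot g,\ zg,\ z'\omega(g)),\qquad \sigma g'=\sigma\,\omega^{-1}(g').$$
These are free right actions with the same orbits. Each orbit thus carries a source graph and a target graph, and the two metrics differ by a factor at most $K$. The construction is symmetric in source and target. Both actions descend to free actions on $\bar\Sigma=\Omega\times\hat G$.

Write $z=(\ell(\sigma),p(\sigma))$ and $z'=(\ell'(\sigma),p'(\sigma))$ for the lamps and cursors. Put $\Sigma_A=p^{-1}(A)$ and $\Sigma'_B=p'^{-1}(B)$. The sets $\Sigma_x$ and $\Sigma'_y$ are the source and target *levels*. We use two operations within an orbit:

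- $\sigma^x$ has source cursor $x$ and the same source lamps as $\sigma$;
- $\sigma+\lambda$ has source lamps $\ell(\sigma)+\lambda$ and the same source cursor as $\sigma$.

For $y\in H'$ and $\lambda'\in\Lambda'$, the target operations $\sigma^y$ and $\sigma+\lambda'$ are defined in the same way.

A measure is $G$-invariant if and only if it is $G'$-invariant. It is then preserved by every Borel injection that moves points within their orbits. A $\Lambda$-invariant measure on $\Sigma_1$ extends uniquely to an invariant measure on $\Sigma$. Ergodicity of an invariant measure is equivalent to ergodicity of $\Lambda$ on a source level, and to ergodicity of $\Lambda'$ on a target level.

An ergodic invariant measure $\nu$ is **balanced** if $\nu(\Sigma_x)=1$ and $\kappa:=\nu(\Sigma'_y)<\infty$.

Given such a measure, a **source $A$-set** is a set $E\subset\Sigma$ that is invariant, modulo null sets, under all maps $\sigma\mapsto\sigma^x$ and under $\sigma\mapsto\sigma+\lambda$ for $\lambda\in\Lambda_A$. Its mass $\mu(E)=\nu(E\cap\Sigma_x)$ is independent of $x$. Define **target $B$-sets** symmetrically, with mass $\mu'(E')=\nu(E'\cap\Sigma'_y)/\kappa$.

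A sequence of subsets *exhausts* a group if every element lies in all but finitely many of them.

**Lemma 2 (divisibility).** *Let $\nu$ be balanced, and choose $y_0$ so that $Z=\Sigma_1\cap\Sigma'_{y_0}$ has positive measure. Let $A_i$ exhaust $H$, and let $A_i^+\supset A_i$ satisfy $|A_i^+\setminus A_i|\le k$. Let $B_i$ exhaust $H'$, and let $y_i\in B_i$ tend to infinity. Put $E'_i=\{\sigma:\ell'(\sigma)(y_i)=0\}$. Assume:*

1. *There are source $A_i$-sets $E_i$ with $\nu(Z\cap(E_i\triangle E_i'))\to0$.*
2. *For every sequence of source $A_i^+$-sets $V_i$, there are target $B_i$-sets $V_i'$ with $\nu(Z\cap(V_i\triangle V_i'))\to0$.*

*Then $m\mid n^k$.*

*Proof.* By ergodicity, the averages of $1_Z$ over $\Lambda_{N_r(1)}$ converge in $L^1(\Sigma_1)$ to $\nu(Z)$. Hence $\nu(Z\cap X_i)-\nu(Z)\mu(X_i)\to0$ for any source $A_i$-sets $X_i$. Likewise $\nu(Z\cap X_i')-\nu(Z)\mu'(X_i')\to0$ for any target $(B_i\setminus\{y_i\})$-sets $X_i'$. For $V_i,V_i'$ as in (2), it follows that
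$$\mu(E_i\cap V_i)=\mu'(E_i'\cap V_i')+o(1)=\tfrac1m\mu'(V_i')+o(1)=\tfrac1m\mu(V_i)+o(1).$$
The middle equality holds because $V_i'$ is invariant under the lamp at $y_i$.

Let $f_i$ be the average of $1_{E_i}$ over $\Lambda_{A_i^+\setminus A_i}$. Apply the display to the source $A_i^+$-sets $\{f_i>1/m\}$ and to their complements. This gives $\int_{\Sigma_1}|f_i-1/m|\,d\nu\to0$. Since $f_i$ takes values in $n^{-k}\mathbb Z$, we get $1/m\in n^{-k}\mathbb Z$. ∎

## 3. Quadrilaterals over a tree

In Sections 3–5, $H$ and $H'$ are copies of $\mathbb Z_2*\mathbb Z_2*\mathbb Z_2$. Their Cayley graphs are the $3$-regular trees $T$ and $T'$. Positive constants $c,C$ depend only on $K,n,m$ and may change from line to line.

A *half-tree* is a component of the complement of an edge. Its *root* is its vertex on that edge. We use the standard inequalities $|A|\le|\partial A|$ for finite $A\subset T$, and $\|f\|_2\le C\|\nabla f\|_2$ for $f\in\ell^2(T)$.

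**Lemma 3.** *Let $\nu$ be an invariant measure on $\bar\Sigma$ whose levels have measure $1$. Let $A$ be a half-tree and $U=\{p\in A\}$. There is a $\Lambda'$-invariant set $V$ with $\nu(U\triangle V)\le C$. There is also a $\Lambda'$-invariant set of finite positive measure.*

*Proof.* Let $w_t$ be the lazy simple random walk on $G'$, and let $P$ be its operator on $L^2(\nu)$. Integrate the tree inequality over the copies $\{\sigma^x:x\in T\}$ of $T$. Since each source edge has target length at most $K$, we obtain
$$\|f\|^2\le C\sum_{s'}\|f-f(\,\cdot\,s')\|^2,$$
where $s'$ runs over the generators of $G'$. Thus $\|P\|\le1-c$.

We claim that for every $\lambda'\in\Lambda'$,
$$\nu\{\sigma\in U:\sigma\lambda'\notin U\}\le C.\tag{1}$$
Let $Z$ be a subset of this set with finite measure. Let $e$ be the edge bounding $A$, and put $\Gamma=\{d(p,e)\le K\}$, so that $\nu(\Gamma)\le C$. Fix a lamp generator $a$ of $G'$ and put $b_t=w_taw_t^{-1}\in\Lambda'$.

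For $\sigma\in Z$, set $\tau=\sigma\lambda'$ and consider the quadrilateral with vertices $\sigma,\sigma b_t,\tau b_t,\tau$. Since $b_t$ commutes with $\lambda'$, the sides $(\sigma,\tau)$ and $(\sigma b_t,\tau b_t)$ have source length at most $L=K|\lambda'|$. For the two long sides take the target path
$$\sigma w_0,\dots,\sigma w_t,\ \sigma b_tw_t,\dots,\sigma b_tw_0$$
and the corresponding path from $\tau$.

Suppose both long sides avoid $\Gamma$. Replace their edges by source paths of length at most $K$. The first side has its cursor in $A$ and changes only lamps in $A$. The second has its cursor outside $A$ and changes only lamps outside $A$. Both short sides therefore cross $e$, so their cursors stay within $L$ of $e$.

The lamp changes around the quadrilateral sum to zero. Hence $\ell(\sigma b_t)-\ell(\sigma)$ is supported within $L$ of $e$. This bounds the distance from $\sigma$ to $\sigma b_t$, and so $|b_t|$, in terms of $L$. But $|b_t|\to\infty$ in probability. So a long side meets $\Gamma$ with probability tending to $1$, uniformly in $\sigma$.

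On the other hand, $b_tw_s=w_s\cdot uau^{-1}$, where $u=w_s^{-1}w_t$ is independent of $w_s$. For each fixed $g'\in G'$,
$$\mathbb E\,\nu\{\sigma\in Z:\sigma w_sg'\in\Gamma\}=\langle1_Z,P^s1_{\Gamma g'^{-1}}\rangle\le(1-c)^s\sqrt{\nu(Z)\nu(\Gamma)}.$$
The same holds for $Z\lambda'$. Summing over both long sides and letting $t\to\infty$ gives $\nu(Z)\le C\sqrt{\nu(Z)}$. This proves (1).

The $\Lambda'$-orbit of $1_U$ in the affine Hilbert space $1_U+L^2(\nu)$ thus has diameter at most $C$. Its circumcentre $h$ is invariant, and we take $V=\{h>1/2\}$.

The set $V$ is not $G'$-invariant modulo null sets, since its measure in a level tends to $1$ deep in $A$ and to $0$ deep outside $A$. So $V\triangle Vs'$ has positive measure for some generator $s'$. This measure is finite because $\nu(U\triangle Us')$ is finite. The set $V\triangle Vs'$ is $\Lambda'$-invariant because $\Lambda'$ is normal. ∎

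**Lemma 4.** *Every ergodic invariant measure $\bar\nu$ on $\bar\Sigma$ with levels of measure $1$ is the projection of a balanced measure. In particular, balanced measures exist.*

*Proof.* Take a $\Lambda'$-invariant set $Z\subset\bar\Sigma$ of finite positive measure. The product of $\bar\nu|_Z$ with Haar measure on $\mathbb Z_m^{H'}$ is a finite $\Lambda'$-invariant measure on $\Sigma'_1$. Extend it to an invariant measure $\nu_1$ on $\Sigma$. Its projection to $\bar\Sigma$ is absolutely continuous with respect to $\bar\nu$.

Lemma 3, with source and target exchanged, gives a $\Lambda$-invariant set of finite positive $\nu_1$-measure. After intersecting with a level and translating, we may assume that it lies in $\Sigma_1$. The normalized restriction of $\nu_1$ to this set is $\Lambda$-invariant. Its projection is absolutely continuous with respect to $\bar\nu|_{\{p=1\}}$, hence equal to it by ergodicity.

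Almost every ergodic component has the same projection. Extend one such component to an ergodic measure $\nu$ on $\Sigma$. The preimage of $Z$ is $\Lambda'$-invariant, so it is a union of target levels modulo null sets. It has finite positive measure, so $\nu$ is balanced.

Finally, a measure $\bar\nu$ exists because $\Lambda$ is amenable and the levels of $\bar\Sigma$ are compact. ∎

For a balanced measure and sets $A\subset T$, $B\subset T'$, define
$$A^\sharp=\{y:\nu(\Sigma'_y\cap\Sigma_A)>\kappa/2\},\qquad B^\flat=\{x:\nu(\Sigma_x\cap\Sigma'_B)>1/2\}.$$
Both operations preserve inclusions and disjointness.

**Proposition 5.** *Let $\nu$ be balanced. Then $C^{-1}\le\kappa\le C$. There are mutually quasi-inverse quasi-isometries $\beta:T\to T'$ and $\beta':T'\to T$, with all constants at most $C$, such that the following statements and their symmetric versions hold.*

*(a) For any $A\subset T$: if $N_C(\beta'y)\subset A$ then $y\in A^\sharp$, and if $N_C(\beta'y)\cap A=\emptyset$ then $y\notin A^\sharp$.*

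*(b) If $A$ is a half-tree and $E$ is a source $A$-set, then*
$$\nu\big((E\cap\Sigma_A)\setminus\Sigma'_{A^\sharp}\big)\le C\mu(E).$$

*(c) If moreover $x$ is the root of $A$, then*
$$\nu\big(E\cap\Sigma_x\cap\{d(p',\beta x)>k\}\big)\le Ce^{-ck}\mu(E).$$

*Proof.* Let $A$ be a half-tree with root $x$. The preimage of the set $V$ of Lemma 3 is a union of target levels. Among such unions, $\Sigma'_{A^\sharp}$ best approximates $\Sigma_A$. Hence
$$\nu(\Sigma_A\triangle\Sigma'_{A^\sharp})\le C.\tag{2}$$
Comparing both sets with their translates by target generators gives $\kappa|\partial A^\sharp|\le C$. Also $\partial A^\sharp\ne\emptyset$ by (2), so $\kappa\le C$. By symmetry $\kappa\ge C^{-1}$, and therefore $|\partial A^\sharp|\le C$.

*Proof of (b).* For $\sigma\in\Sigma'_1$, let $X(\sigma)=\{y:\sigma^y\in E\cap\Sigma_A\}$. A target edge can leave $E\cap\Sigma_A$ only from a point with $d(p,x)\le K$. Thus $\int|\partial X|\,d\nu\le C\mu(E)$.

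By (2), $X\setminus A^\sharp$ is almost surely finite, whereas $T'\setminus A^\sharp$ is infinite. So if $X\setminus A^\sharp$ is non-empty, then $\partial X\ne\emptyset$ and
$$|X\setminus A^\sharp|\le|\partial X|+|\partial A^\sharp|\le C|\partial X|.$$
Integrating proves (b).

*Concentration near finitely many vertices.* Let $A_1,A_2$ be the two half-trees forming $A\setminus\{x\}$. Let $Y$ be the set of endpoints of the edges in $\partial A_1^\sharp$, so $|Y|\le C$.

Suppose $\sigma\in E\cap\Sigma_x$ and $d(p'\sigma,Y)>k$. Then $N_k(p'\sigma)$ is contained in $A_1^\sharp$ or disjoint from it, so it misses $A_i^\sharp$ for some $i$. For each of the exponentially many $v\in A_i\cap N_{k/K}(x)$, the point $\sigma^v$ lies in $(E\cap\Sigma_{A_i})\setminus\Sigma'_{A_i^\sharp}$. By (b),
$$\nu\big(E\cap\Sigma_x\cap\{d(p',Y)>k\}\big)\le Ce^{-ck}\mu(E).\tag{3}$$

*Concentration near one vertex.* Let $\beta x$ be a median of the law of $p'$ on $\Sigma_x$, so that each component of $T'\setminus\{\beta x\}$ has mass at most $1/2$. Suppose $y\in Y$ and $d(y,\beta x)>3k$. Let $\alpha\le1/2$ be the mass of $N_k(y)$. Let $B$ be the half-tree containing $y$ but not $\beta x$ whose root is at distance $k+1$ from $\beta x$.

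For each $v\in N_{k/K}(x)$, the level $\Sigma_v$ has measure at least $\alpha$ inside $\Sigma'_B$ and at least $1/2$ outside it. It therefore contributes at least $\alpha$ to $\nu(\Sigma'_B\triangle\Sigma_{B^\flat})\le C$. Hence $\alpha\le Ce^{-ck}$. Together with (3), this proves (c) for $E=\Sigma$. Define $\beta'$ symmetrically.

*Conclusion.* Moving the source cursor one step moves $p'$ by at most $K$. So $\beta$ is $C$-Lipschitz, and likewise $\beta'$. Some $y\in N_C(\beta x)$ has $\nu(\Sigma_x\cap\Sigma'_y)\ge c$, and the symmetric tail bound then gives $d(x,\beta'y)\le C$. Thus $d(x,\beta'\beta x)\le C$, and similarly $d(y,\beta\beta'y)\le C$.

The symmetric tail bound also gives (a). By (a), $Y\subset N_C(\beta x)$, so (3) gives (c) in general. ∎

We will also use **tours**. Let $A\subset T$ be connected, $x\in A$ and $\lambda\in\Lambda_A$. Walking around the subtree spanned by $x$ and the support of $\lambda$ gives a source path from each $\sigma\in\Sigma_x$ to $\sigma+\lambda$. This path has at most five points in each level. Consequently, for every source $A$-set $E$ and measurable set $\Gamma$,
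$$\int_{E\cap\Sigma_x}\#\{\text{points of the tour in }\Gamma\}\,d\nu\le5\,\nu(E\cap\Sigma_A\cap\Gamma).\tag{4}$$
The bound does not depend on $\lambda$. The same holds in the target.

## 4. Boxes do not fold

The *box* of width $w$ over a segment consists of all lamp changes in the $w$-neighbourhood of the segment, with the cursor on the segment. The following statement holds for every box, whatever the lamps outside it are.

**Proposition 6.** *There is $w=w(K,n,m)$ and an integer $R=R(K,n,m)$ with the following property. Let $\sigma\in\Sigma$, let $[u,u']\subset T$ have length $2Rk$ with $k\ge1$, and put $W=N_w([u,u'])$. There is a coupling $(\lambda_0,\lambda_k)$ of two uniform elements of $\Lambda_W$ such that*
$$\mathbb P\Big[d\big(p'((\sigma+\lambda_0)^u),\ p'((\sigma+\lambda_k)^{u'})\big)<k\Big]\le Ck^{-1/2}.$$

We first study a single block. The definitions involve positive integers $D,M,R,r$ and a constant $c_0>0$.

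Let $I=[x^-,x^+]$ have length $2R$ and midpoint $x$. Let $A_I$ be the component of $T\setminus\{x^-,x^+\}$ containing $x$. The *label* of $\sigma\in\Sigma_x$ is
$$(y^-,y,y^+)=\big(p'(\sigma^{x^-}),\,p'(\sigma),\,p'(\sigma^{x^+})\big).$$
Let $B$ consist of the vertices of $N_r([y^-,y^+])$ whose projection to $[y^-,y^+]$ is at distance at least $D$ from both endpoints. Then
$$|B|\ge2^r\big(d(y^-,y^+)-2D\big).\tag{5}$$

Call $\sigma,\tau\in\Sigma_x$ *$I$-equivalent* if they lie in one orbit, have the same label, and satisfy
$$\ell(\sigma)-\ell(\tau)\in\Lambda_{A_I},\qquad \ell'(\sigma)-\ell'(\tau)\in\Lambda'_B.$$
Call $\sigma$ *good* for $I$ if $d(y^-,y^+)\ge c_0R$ and its class has at least $m^{|B|}/M$ elements. Otherwise call it *bad*.

**Lemma 7.** *There is $c_0=c_0(K,n,m)>0$ such that for every $\varepsilon>0$ there are $D,M,R_0$ with the following property. For all $R,r\ge R_0$ and all sufficiently large $w$, for every $I$ and every $\sigma\in\Sigma_x$, at most a fraction $\varepsilon$ of the points of $\sigma+\Lambda_{N_w(x)}$ are bad.*

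*Proof.* We first show that the bad set has measure at most $\varepsilon/2$ for every balanced $\nu$. By Proposition 5(c), there is $D_0=D_0(\varepsilon)$ such that, outside a set of measure $\varepsilon/4$, the entries of the label are within $D_0$ of $\beta x^-,\beta x,\beta x^+$ respectively. The number of such labels is bounded in terms of $D_0$. Fix one, and let $Z\subset\Sigma_x$ be the set of points that have it.

Since $\beta$ is a quasi-isometry with uniform constants, $d(y^-,y^+)\ge c_0R$ for large $R$, with $c_0$ independent of $\varepsilon$. By the Morse lemma, $y$ is within $C+2D_0$ of $[y^-,y^+]$. So $B$ is a subtree containing $y$ once $R,r$ are large compared with $D,D_0$.

Put $\Gamma=\{d(p,\{x^-,x^+\})\le K\}$. The set $B$ is at distance at least $D-D_0$ from $\beta x^\pm$, so
$$\nu(\Gamma\cap\Sigma'_B)\le Ce^{-c(D-D_0)}.$$
Let $\sigma\in Z$ and $\lambda'\in\Lambda'_B$. If the target tour from $\sigma$ to $\sigma+\lambda'$ avoids $\Gamma$, it changes no source lamp outside $A_I$.

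Let $Z^*$ consist of those $\sigma\in Z$ whose source lamps outside $A_I$ are shared by more than half of $\sigma+\Lambda'_B$. Averaging (4) over $\lambda'$ gives $\nu(Z\setminus Z^*)\le Ce^{-c(D-D_0)}$.

Any two points of $Z^*$ in one $\Lambda'_B$-coset are $I$-equivalent. The cosets in which $Z^*$ has density less than $1/M$ contain a part of $Z^*$ of measure at most $\kappa/M$. So the bad points of $Z$ have measure at most $Ce^{-c(D-D_0)}+C/M$. Choose $D,M$ so that the sum over labels is at most $\varepsilon/4$, and then choose $R_0$.

To finish, translate so that $x=1$, which leaves finitely many choices of $I$. Badness depends only on the restriction of $\omega$ to a fixed ball. It therefore defines a clopen subset of the compact level $\{p=1\}$ of $\bar\Sigma$. By Lemma 4 and ergodic decomposition, this set has measure at most $\varepsilon/2$ for every $\Lambda$-invariant probability measure.

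If the conclusion failed for arbitrarily large $w$, a weak limit of the uniform measures on the offending cosets would be $\Lambda$-invariant. It would give this set measure at least $\varepsilon$, a contradiction. ∎

*Proof of Proposition 6.* **Constants.** Put $\varepsilon=\min(1/4,c_0/(32K))$, and take $D,M,R_0$ from Lemma 7. Choose $R\ge R_0$ with $3c_0R/8\ge3D+10$. Let $q$ be such that every ball of radius $j$ in $G'$ has at most $q^j$ elements. Choose $r\ge R_0$ with
$$q^{2KR+1}Mm^{-2^r}\le\tfrac12.\tag{6}$$
Equivalence classes have bounded diameter. We can therefore choose $w$ so that Lemma 7 applies and each $I$-class lies in a coset of $\Lambda_{N_w(x)}$. Let $L\ge1$ bound the target distance between $\tau$ and $\tau+\zeta$ for $\tau\in\Sigma_{x^-}$ and $\zeta\in\Lambda_{N_w(x)}$. Put $\eta=1/(2L)$.

**The process.** Divide $[u,u']$ into consecutive blocks $I_i=[x_i^-,x_i^+]$ with midpoints $x_i$, for $1\le i\le k$. The sets $A_{I_i}$ are pairwise disjoint. Abbreviate $(\sigma+\lambda)^v$ to $(\lambda,v)$. Start with $\lambda_0$ uniform in $\Lambda_W$, and at step $i$ do the following.

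1. Put $\lambda_i^*=\lambda_{i-1}+\zeta_i$. Independently of all other choices, $\zeta_i$ is uniform in $\Lambda_{N_w(x_i)}$ with probability $\eta$, and is zero otherwise.
2. Choose $(\lambda_i,x_i)$ uniformly in the $I_i$-class of $(\lambda_i^*,x_i)$.

Both operations preserve the uniform law. Call step $i$ good or bad according to the point $(\lambda_i^*,x_i)$.

**Few steps are bad.** On $L^2(\Lambda_W)$, let $\mathsf E_i$ be averaging over $\Lambda_{N_w(x_i)}$, and let $\mathsf Q_i$ be averaging over $I_i$-classes. Put $\mathsf P_i=(1-\eta)\mathrm{Id}+\eta\mathsf E_i$. Let $b_i$ be the indicator of badness and $f_i=b_i-\mathsf E_ib_i$. Lemma 7 gives $\mathsf E_ib_i\le\varepsilon$.

Fix $j$, and set $g_{j+1}=\mathsf Q_jf_j$ and $g_{i+1}=\mathsf Q_i\mathsf P_ig_i$ for $i>j$. Then, for $i>j$,
$$\big|\mathbb E f_j(\lambda_j^*)f_i(\lambda_i^*)\big|=|\langle\mathsf P_ig_i,f_i\rangle|\le\|g_i-\mathsf E_ig_i\|,$$
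$$\eta\|g_i-\mathsf E_ig_i\|^2\le\|g_i\|^2-\|g_{i+1}\|^2.$$
By telescoping and Cauchy–Schwarz, these correlations sum over $i$ to at most $\sqrt{k/\eta}$. Hence $\mathbb E\big(\sum_if_i(\lambda_i^*)\big)^2\le Ck^{3/2}$. Chebyshev's inequality shows that, with probability at least $1-Ck^{-1/2}$,
$$\#\{\text{bad steps}\}\le2\varepsilon k,\qquad\#\{i:\zeta_i\ne0\}\le2\eta k.\tag{7}$$

**Counting runs.** Condition on $\lambda_0$ and on values of the $\zeta_i$ satisfying the second bound in (7). During step $i$, a run of the process passes through
$$(\lambda_{i-1},x_i^-)\to(\lambda_i^*,x_i^-)\to(\lambda_i^*,x_i)\Rightarrow(\lambda_i,x_i)\to(\lambda_i,x_i^+).$$
Its *itinerary* is the list of elements of $G'$ effecting the single arrows. The first arrow has length at most $L$ and is trivial when $\zeta_i=0$. The other two have length at most $KR$. So there are at most $q^{(2KR+1)k}$ itineraries.

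The double arrow preserves the label $(y_i^-,y_i,y_i^+)$ and changes only target lamps in the associated set $B_i$. The itinerary therefore determines all labels. It also determines the polygonal path in $T'$ through
$$p'(\lambda_0,u),\ y_1^-,\ y_1^+,\ \dots,\ y_k^-,\ y_k^+=p'(\lambda_k,u').$$
Suppose the subtree traced by this polygon has $e$ edges. Its $r$-neighbourhood contains every $B_i$ and has at most $2^r(e+3)$ vertices. A given itinerary thus allows at most $m^{2^r(e+3)}$ final points.

The final point determines the whole run. Indeed,
$$\lambda_k-\lambda_0-\sum_i\zeta_i=\sum_i(\lambda_i-\lambda_i^*),$$
and the summands on the right are supported in the disjoint sets $A_{I_i}$.

Put $S=\sum_{i\text{ good}}(d(y_i^-,y_i^+)-2D)$. By (5), a run has conditional probability at most $M^km^{-2^rS}$. Summing over runs and using (6),
$$\mathbb P[S\ge e+3+k\mid\lambda_0,\zeta]\le q^{(2KR+1)k}M^km^{-2^rk}\le2^{-k}.$$

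**Displacement.** We may now assume (7) and $e\ge S-k-3$. Then $S\ge\frac k2(c_0R-2D)$, and the polygon has length at most $S+(2D+4KR\varepsilon+1)k$. A path in a tree traverses each of its edges at least twice, except those on the geodesic between its endpoints. The distance between the endpoints is therefore at least
$$2e-\text{length}\ \ge\ S-(2D+4KR\varepsilon+3)k-6\ \ge\ \big(\tfrac38c_0R-3D-3\big)k-6\ \ge\ k.\qquad∎$$

## 5. Transfer of invariant sets

Fix a balanced measure $\nu$. Let $A$ be a half-tree with root $x$, and let $E'\subset\Sigma$ be measurable. On $\Sigma_x$, take the conditional expectation of $1_{E'}$ with respect to the sets invariant under adding elements of $\Lambda_A$. The *majority set* $\mathcal M_A(E')$ is the source $A$-set whose intersection with $\Sigma_x$ is the set where this expectation exceeds $1/2$.

By Proposition 5(a), $d(\beta x,A^\sharp)\le C$.

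**Lemma 8.** *If $E'$ is a target $N_D(A^\sharp)$-set, then for every source $A$-set $E$,*
$$\nu\big(E\cap\Sigma_x\cap(E'\triangle\mathcal M_A(E'))\big)\le C\mu(E)/D.$$

*Proof.* We may assume $D$ is large. Fix $\lambda\in\Lambda_A$, and consider the tour from $\sigma\in E\cap\Sigma_x$ to $\sigma+\lambda$. By Proposition 5(c), it starts with $d(p',A^\sharp)\le D/4$, except on a set of measure at most $Ce^{-cD}\mu(E)$.

Membership in $E'$ can change only when $d(p',A^\sharp)>D-K$. If it does change, the tour has at least $cD$ points outside $\Sigma'_{A^\sharp}$. By (4) and Proposition 5(b),
$$\int_{E\cap\Sigma_x}|1_{E'}(\sigma)-1_{E'}(\sigma+\lambda)|\,d\nu\le C\mu(E)/D.$$
Average over finite subgroups exhausting $\Lambda_A$. The same bound then holds for the difference between $1_{E'}$ and its conditional expectation. This difference has absolute value at least $1/2$ on $E'\triangle\mathcal M_A(E')$. ∎

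The next lemma shows that a majority set is exactly invariant under lamps outside the half-tree that defines it.

**Lemma 9.** *For every $R_1$ there is $D$ with the following property. Let $A_0\subset A\subset T$, where $A_0$ is a half-tree with root $x_0$ and $\partial A$ lies in $N_{R_1}(x_0)$. If $E'$ is a target $N_D(A^\sharp)$-set, then $\mathcal M=\mathcal M_{A_0}(E')$ is a source $A$-set.*

*Proof.* Let $E$ be any source $A_0$-set of positive mass, and choose $\sigma$ according to the normalized measure on $E\cap\Sigma_{x_0}$. Let $x_0,x_1,\dots$ be a geodesic ray that is eventually in $A$. Choose $\theta\in\mathbb Z_n^T$ independently, according to Haar measure. Put
$$W_k=N_w([x_0,x_{2Rk}]),\qquad z_0=\sigma,\qquad z_k=(\sigma+\theta|_{W_k})^{x_{2Rk}}\quad(k\ge1).$$
Consecutive points $z_k$ are at distance at most $C$. Join them by target geodesics.

**Claim.** *For $D$ depending only on $R_1,K,n,m$, the function $1_{E'}$ is constant along this path with probability at least $0.9$.*

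Put $\rho_k=d(p'z_k,\beta x_0)$. Apply Proposition 6 to $[x_0,x_{2Rk}]$. Every translate $E+\lambda_0$ is a source $A_0$-set, so Proposition 5(c) controls the initial point of the coupling. We obtain
$$\mathbb P[\rho_k<k/2]\le Ck^{-1/2}.$$
The sequence $\rho_k$ is $C$-Lipschitz. So if $\rho_k<k/4$, then $\rho_j<j/2$ for all $j\in[k,(1+c)k]$. Markov's inequality, applied to $\sum_{j\ge k_*}j^{-1}1_{\{\rho_j<j/2\}}$, gives
$$\mathbb P[\rho_k\ge k/4\text{ for all }k\ge k_*]\ge1-Ck_*^{-1/2}.$$

By Proposition 5(a), $\partial A^\sharp$ lies within $C(R_1+1)$ of $\beta x_0$. We can therefore choose $k_*=k_*(R_1)$ so that, with probability at least $0.95$, the target cursor never crosses $\partial A^\sharp$ after $z_{k_*}$.

The law of $z_k$ is at most $\mu(E)^{-1}\nu|_{\Sigma_{x_{2Rk}}}$. Hence $\mathbb P[p'z_k\in A^\sharp]\to1$, by Proposition 5(a) and (c). So, with probability at least $0.95$, the target cursor stays in $A^\sharp$ after $z_{k_*}$.

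By Proposition 5(c), with probability at least $0.95$ it stays within $Ck_*$ of $\beta x_0$ before $z_{k_*}$. Since $d(\beta x_0,A^\sharp)\le C$, the claim follows.

Now fix $v\in A$. We show that, for large $D$,
$$\mathbb P[1_{E'}(\sigma)=1_{E'}(\sigma+\delta_v)]\ge0.8.\tag{8}$$
If $d(x_0,v)\le R_1$, the two points are at target distance at most $K(2R_1+1)$, and Proposition 5(c) suffices. Otherwise choose a ray through $v$; it remains in $A$ beyond $v$. Apply the claim to $(\sigma,\theta)$, and also to $(\sigma+\delta_v,\theta-\delta_v)$ with the set $E+\delta_v$. The two sequences $z_k$ coincide once $v\in W_k$, which proves (8).

For large $D$, Lemma 8 shows that $1_{\mathcal M}$ and $1_{E'}$ agree at both $\sigma$ and $\sigma+\delta_v$ with probability at least $0.8$. So $1_{\mathcal M}(\sigma)=1_{\mathcal M}(\sigma+\delta_v)$ with probability at least $0.6$.

This holds for every source $A_0$-set $E$ of positive mass. But $\{\sigma:1_{\mathcal M}(\sigma)\ne1_{\mathcal M}(\sigma+\delta_v)\}$ is itself a source $A_0$-set, so it is null. The elements $\delta_v$ generate $\Lambda_A$. ∎

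**Proposition 10.** *For every $R_1$ there are $D,C_1$ with the following property. Suppose $\partial A$ lies in $N_{R_1}(o)$ and $x\in A\setminus N_{R_1}(o)$. For every target $N_D(A^\sharp)$-set $E'$, there is a source $A$-set $E$ with*
$$\nu(\Sigma_x\cap(E\triangle E'))\le C_1/d(x,o).$$
*The symmetric statement also holds.*

*Proof.* Let $A_0\subset A$ be the component of $T\setminus N_{R_1}(o)$ containing $x$. Let $A_0\supset A_1\supset\dots\supset A_j$ be the half-trees whose roots $x_0,\dots,x_j=x$ form a geodesic. Put $\mathcal M_i=\mathcal M_{A_i}(E')$. For large $D$, Lemma 9 shows that $\mathcal M_0$ is a source $A$-set and that each $\mathcal M_{i+1}$ is a source $A_i$-set.

Suppose the source $A_i$-set $\mathcal M_i\triangle\mathcal M_{i+1}$ has positive mass. Choose $\sigma$ at random in its intersection with $\Sigma_{x_i}$. For large $D$, each of the three equalities
$$1_{\mathcal M_i}(\sigma)=1_{E'}(\sigma)=1_{E'}(\sigma^{x_{i+1}})=1_{\mathcal M_{i+1}}(\sigma)$$
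has probability at least $0.9$. This follows from Lemma 8 for the outer two and from Proposition 5(c) for the middle one. It is a contradiction, so $\mathcal M_0=\mathcal M_j$ modulo null sets.

By Proposition 5(a), $N_{cj}(A_j^\sharp)\subset A^\sharp$ for $j\ge C$. Lemma 8 applied to $A_j$ now gives the estimate, with $E=\mathcal M_0$. ∎

**Proof of Theorem 1 for virtually free bases.** If $H$ is virtually free, then both $H$ and $H'$ are bilipschitz equivalent to the $3$-regular tree [W]. A bilipschitz bijection of bases induces one of lamplighters, so we are in the setting of Sections 3–5.

Take a balanced measure (Lemma 4), and $y_0$ as in Lemma 2. Let $A_i$ be a half-tree containing $1$ whose root $x_i$ is at distance $i$ from $1$. These sets exhaust $T$. Take $D$ from Proposition 10 with $R_1=1$.

By Proposition 5(a), there is $y_i\notin N_D(A_i^\sharp)$ at bounded distance from $\beta x_i$. The set $E_i'=\{\ell'(y_i)=0\}$ is a target $N_D(A_i^\sharp)$-set. So Proposition 10, with $x=1$, gives hypothesis (1) of Lemma 2.

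Put $B_i=A_i^\sharp\cup\{y_i\}$. These sets exhaust $T'$, and $\partial B_i$ lies within bounded distance of $\beta x_i$. The symmetric form of Proposition 10 gives $D'$, independent of $i$, such that hypothesis (2) holds with
$$A_i^+=A_i\cup N_{D'}(B_i^\flat).$$
By Proposition 5(a) and its symmetric form, $A_i^+$ lies in a uniformly bounded neighbourhood of the half-tree $A_i$. So $|A_i^+\setminus A_i|$ is bounded, and Lemma 2 applies. ∎

## 6. Bases that are not virtually free

Suppose now that $H$, and hence $H'$, is not virtually free. By Dunwoody's theorem [Dun], each is the fundamental group of a finite graph of groups with finite edge groups, whose vertex groups are finite or one-ended. The one-ended vertex groups are finitely presented and undistorted, and at least one occurs. Call their left cosets *pieces*.

We use three standard properties of such splittings (see [PW]). They follow from the fact that the edges of the Bass–Serre tree give separating sets of bounded diameter.

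- **(P1)** For each $s$, the $s$-neighbourhoods of two distinct pieces intersect in a set of uniformly bounded diameter.
- **(P2)** Given distinct pieces $Q,Q_1$, there is a partition $X\sqcup X_1$ of the group with finite edge boundary such that every piece lies within a uniform distance of one part, with $Q$ near $X$ and $Q_1$ near $X_1$.
- **(P3)** A quasi-isometric embedding of a one-ended group $P$ has image within bounded distance of a piece. The bound depends only on $P$, the splitting, and the constants of the embedding.

A *leaf* of a lamplighter group is a set on which the lamp configuration is constant. The embedding theorem of [GT] states that every coarse embedding of a finitely presented one-ended group into $G'$ has image in a bounded neighbourhood of a leaf. For completeness we deduce the uniform form that we need.

**Lemma 11.** *For $K$-bilipschitz embeddings $\rho:P\to G'$ of a fixed finitely presented one-ended group, the size of this neighbourhood is uniformly bounded.*

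*Proof.* Let $L$ bound the lengths of the relators of $P$. For $y\in H'$, put $S_y=\{x:d(p'\rho(x),y)\le K\}$. This set is finite by the embedding theorem. Its $L$-connected components have uniformly bounded diameter. Otherwise, translating and taking a pointwise limit would give an embedding for which some $S_y$ is infinite.

The function $f_y(x)=\ell'(\rho(x))(y)$ changes only across edges with both endpoints in $S_y$. A relator loop meets at most one component of $S_y$. So the restriction of the coboundary $df_y$ to one component is a cocycle, and hence the coboundary of a function. Since $P$ is one-ended, this function can be chosen to vanish outside a uniformly bounded neighbourhood of the component.

Thus $f_y$ equals a constant $\alpha(y)$ outside a uniformly bounded neighbourhood of $S_y$. It follows that the lamps of $\rho(x)$ agree with $\alpha$ outside a ball of uniformly bounded radius about its cursor. ∎

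**Proposition 12.** *For every $\varphi\in\Omega$, there is a quasi-isometry $\beta:H\to H'$ such that $d(p'\varphi(\lambda,x),\beta x)$ is bounded on $G$.*

*Proof.* Call $\{\lambda\}\times P$ a *flat* with base $P$ when $P$ is a piece. By Lemma 11 and (P3), both $\varphi$ and $\varphi^{-1}$ send flats into uniform neighbourhoods of flats. No flat lies in a bounded neighbourhood of a different flat. So $\varphi$ induces a bijection on flats.

We show that flats with the same base have images with the same base. Suppose instead that the images of $\{\lambda\}\times P$ and $\{\lambda_1\}\times P$ have bases $Q\ne Q_1$. Take $X,X_1$ from (P2), and write $y=p'\circ\varphi$. Fix $x\in P$ and let $v\to\infty$ in $P$. Below, "bounded" means independently of $v$.

The points $y(\lambda,v)$ and $y(\lambda_1,v)$ go deep into $X$ and $X_1$ respectively. The flat $\{\lambda+\delta_v\}\times P$ is adjacent to $\{\lambda\}\times P$ at $v$. So the base of its image lies near $X$, and in particular $y(\lambda+\delta_v,x)$ is within bounded distance of $X$. Likewise $y(\lambda_1+\delta_v,x)$ is within bounded distance of $X_1$. These two cursors are at bounded distance from each other, so both stay in a bounded set.

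Consider the lamp differences
$$\Delta=\ell'\varphi(\lambda+\delta_v,x)-\ell'\varphi(\lambda,x),\qquad\Delta_1=\ell'\varphi(\lambda_1+\delta_v,x)-\ell'\varphi(\lambda_1,x).$$
Since images of flats are uniformly close to leaves, $\Delta$ is supported in the union of a bounded set and a ball of bounded radius about $y(\lambda,v)$. The same holds for $\Delta_1$ and $y(\lambda_1,v)$.

The other two sides of this quadrilateral have bounded length, so $\Delta-\Delta_1$ is supported in a bounded set. The two balls are eventually disjoint, so $\Delta$ itself is supported in a bounded set. Then $\varphi(\lambda+\delta_v,x)$ stays at bounded distance from $\varphi(\lambda,x)$, a contradiction.

The same argument applies to $\varphi^{-1}$. So $\varphi$ induces a bijection $P\mapsto P'$ on pieces. Each $x\in H$ lies within a uniform distance of two distinct pieces $P_1,P_2$. For every $\lambda$, the point $y(\lambda,x)$ is then uniformly close to both $P_1'$ and $P_2'$. By (P1), it is uniformly close to $\beta x:=y(0,x)$. The map $\beta$ is Lipschitz, and the same construction for $\varphi^{-1}$ gives a Lipschitz quasi-inverse. ∎

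**End of the proof of Theorem 1.** Fix $\varphi\in\Omega$, and let $C$ be the bound in Proposition 12. Consider the set of points of $\Sigma$ whose entire orbit satisfies $d(p',\beta p)\le C$. It is non-empty, closed and invariant, and its source levels are compact. It therefore carries an ergodic invariant measure $\nu$ with source levels of measure $1$. Within this set each target level meets only finitely many source levels, so $\nu$ is balanced. Take $y_0$ as in Lemma 2.

Choose a finite connected set $Y\subset H$ whose complement has at least two infinite components, and let $g_i\to\infty$ in $H$. Let $A_i$ be the complement of an infinite component of $H\setminus g_iY$ that does not contain $1$. The sets $A_i$ are connected and exhaust $H$. For each $s$, the cardinality $|N_s(A_i)\setminus A_i|$ is bounded independently of $i$.

Choose $y_i\notin N_{C+K}(\beta A_i)$ at bounded distance from $\beta g_i$. Source paths with cursor in $A_i$ do not change the target lamp at $y_i$. So $E_i=\{\sigma:\ell'(\sigma^1)(y_i)=0\}$ is a source $A_i$-set, and it satisfies hypothesis (1) of Lemma 2 with zero error.

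Choose $s$, independent of $i$, so that $B_i=N_s(\beta A_i)$ is connected and contains $y_0$ and $y_i$. These sets exhaust $H'$ if $s$ is large. Choose $s'$, also independent of $i$, so that target paths with cursor in $B_i$ change only source lamps in $A_i^+=N_{s'}(A_i)$. For any source $A_i^+$-set $V_i$, the set $V_i'=\{\sigma:\sigma^{y_0}\in V_i\}$ is a target $B_i$-set, and it satisfies hypothesis (2) with zero error.

By Lemma 2, $m$ divides a power of $n$. This proves Theorem 1, and hence Theorem A and Corollary B. ∎
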